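\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{nonsec}[equation]{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathcal{H}^{n-1}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Bbn}{\overline{B}^n}

\begin{document}

\title{Equilibrium Measures, Cone Points, and Rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Condenser capacity, $p$-harmonic measure, rectifiable set, cone point, obstacle problem, uniformly perfect set.}
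\subjclass[2020]{Primary 31C45; Secondary 28A75, 30C85, 35J92}

\begin{abstract}
We determine the absolutely continuous part of the $p$-harmonic measure on an arbitrary closed set $E\subset\R^n$, $1<p<\infty$. This part is rectifiable. It has the same null sets as the Hausdorff measure $\Hn$ on the vertices of those cones in which $E$ satisfies a thinness condition of Wiener type. For $p=2$ the rectifiability is a theorem of Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa, and Volberg; our proof uses an obstacle problem and no singular integrals. For $p\ge n$ the rest of the measure is carried by an $\Hn$-null set. In particular, the theorems of McMillan, Makarov, and Pommerenke on simply connected plane domains have a counterpart for the conformal capacity of uniformly perfect sets in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

The conformal capacity of a condenser is one of the basic invariants of geometric function theory, and much is known about the way it reflects the metric structure of the plates. For instance, a compact set is uniformly perfect exactly when its capacity density is bounded from below \cite{JV}. Rainio, Sugawa, and Vuorinen \cite{RSV} made this bound explicit by way of the Hausdorff content, and they showed that uniform perfectness can be tested by the capacities of Whitney cubes. Results of this kind tell how much capacity a set has. In this paper we ask where on the set the capacity is located, and how its distribution compares with the Hausdorff measure.

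Let $n\ge2$ and $1<p<\infty$, let $G\subset\R^n$ be open, and let $E\subset G$ be relatively closed. By a \emph{potential} of $(G,E)$ we mean a non-negative function $u\in W^{1,p}_{\rm loc}(G)$ which is $p$-harmonic in $G\setminus E$ and vanishes on $E$, in the sense that $\varphi u\in W_0^{1,p}(G\setminus E)$ for all $\varphi\in C_0^\infty(G)$. We call the potential \emph{positive} if $u>0$ in $G\setminus E$. The formula
\begin{equation}\label{riesz}
\int\varphi\,d\mu_u=-\int|\nabla u|^{p-2}\nabla u\cdot\nabla\varphi\,dy,\quad \varphi\in C_0^\infty(G),
\end{equation}
defines a Radon measure $\mu_u$ on $E$, the \emph{$p$-harmonic measure} in the terminology of \cite{LNV,ALV1}. If $(G,E)$ is a condenser and $1-u$ is its extremal function, then $\mu_u$ is the \emph{equilibrium measure}, whose total mass is the $p$-capacity $\capa_p(G,E)$. The conformal capacity is the case $p=n$. If $p=2$ and $u$ is the Green function of a domain, considered away from its pole, then $\mu_u$ is the harmonic measure.

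For the harmonic measure of a simply connected plane domain our question has a complete answer, due to McMillan \cite{McM}, Makarov \cite{Mak}, and Pommerenke \cite{Pom}; see \cite[Chapter VI]{GM}. The measure is equivalent to length on the \emph{cone points}, that is, on the boundary points which are vertices of open truncated cones contained in the domain. The rest of it is carried by a set of zero length. We look for a description of this kind with no assumption on $E$.

The measure splits into three parts according to the value of the upper density
\[
\Theta(\mu_u,x)=\limsup_{r\to0}\,r^{1-n}\mu_u(B^n(x,r)).
\]
By the density theorems \cite[Thm 6.9]{Mat}, the set $\{\Theta=\infty\}$ is $\Hn$-null, and $\mu_u$ vanishes on all subsets of $\{\Theta=0\}$ of finite $\Hn$-measure. On the remaining set
\[
\Reg(u)=\{x\in E: 0<\Theta(\mu_u,x)<\infty\}
\]
the measure $\Hn$ is $\sigma$-finite and has the same null sets as $\mu_u$. We therefore call the restriction of $\mu_u$ to $\Reg(u)$ the \emph{absolutely continuous part} of $\mu_u$. A set is \emph{rectifiable} if countably many $C^1$ hypersurfaces cover it up to an $\Hn$-null set.

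\begin{theorem}\label{thmRect}
Let $1<p<\infty$ and let $u$ be a potential of $(G,E)$. Then $\Reg(u)$ is rectifiable. In particular, if $T\subset E$ is a Borel set with $\Hn(T)<\infty$ and $\mu_u\ll\Hn$ on $T$, then $\mu_u|_T$ is carried by a rectifiable set.
\end{theorem}

For $p=2$ this is the solution of the one-phase problem for harmonic measure by Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa, and Volberg \cite{AHM}. Their proof writes the gradient of the Green function as a Riesz transform and applies the theorem of Nazarov, Tolsa, and Volberg \cite{NTV}. There is no such representation for $p\ne2$. In that case Lewis and Vogel \cite{LV} and Hofmann, Le, Martell, and Nystr\"om \cite{HLMN} proved uniform rectifiability from hypotheses which hold at all points and scales and which include or imply the Ahlfors regularity of the boundary. To our knowledge, Theorem \ref{thmRect} was not known for any $p\ne2$.

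Our second main result identifies $\Reg(u)$ in terms of the set $E$ alone. Extending the notation of \cite{RSV}, we write
\[
\capa_p(x,E,r)=r^{p-n}\capa_p\big(B^n(x,2r),\,E\cap\Bbn(x,r)\big).
\]
A point $x\in E$ is a \emph{$p$-cone point} if there are a unit vector $e$ and numbers $0<\varepsilon<1/4$ and $r_0>0$ such that $\Bbn(x,2r_0)\subset G$ and
\begin{equation}\label{wiener}
\int_0^{r_0}\capa_p(x+re,E,\varepsilon r)\,\frac{dr}{r}<\infty .
\end{equation}
Thus $E$ may enter a cone with vertex $x$, but it has to be thin there. The set of $p$-cone points is denoted by $C_p(E)$.

\begin{theorem}\label{thmCone}
Let $1<p<\infty$ and let $u$ be a positive potential of $(G,E)$. Then $\Reg(u)$ and $C_p(E)$ differ by an $\Hn$-null set. For $\Hn$-almost every $x\in C_p(E)$ there are a unit vector $e$ and numbers $\alpha>0$, $\beta\ge0$ such that
\begin{equation}\label{asympt}
\frac{u(x+ry)}{r}\to\alpha\,(y\cdot e)^++\beta\,(y\cdot e)^-\quad\text{in }L^p_{\rm loc}(\R^n)\text{ as }r\to0,
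\end{equation}
and the absolutely continuous part of $\mu_u$ is $(\alpha^{p-1}+\beta^{p-1})\,\Hn|_{C_p(E)}$.
\end{theorem}

The closest earlier result is due to Akman, Azzam, and Mourgoglou \cite[Thm III]{AAM}. For $p=2$, and for sets $E$ whose $(n-1)$-dimensional Hausdorff content is uniformly large, they described the sets of absolute continuity by ordinary cone points. For $p=2$, capacity tests like \eqref{wiener} are familiar from the theory of minimal thinness \cite{AE} and from Bishop's work on Poissonian domains \cite{Bi}.

The set $\{\Theta=0\}$ can carry the whole measure when $p=2<n$, as Wolff's snowflakes show \cite{W2}. For the conformal capacity it carries nothing, and the description becomes as complete as in the plane.

\begin{theorem}\label{thmConf}
Let $n\le p<\infty$ and let $u$ be a positive potential of $(G,E)$. Then
\[
\mu_u=k\,\Hn|_{C_p(E)}+\mu_s,
\]
where $0<k<\infty$, the set $C_p(E)$ is rectifiable, and $\mu_s$ is carried by an $\Hn$-null set.
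\end{theorem}

In particular, $\mu_u$ is carried by a set of $\sigma$-finite $\Hn$-measure. For $p=n=2$ this consequence is Wolff's refinement \cite{W1} of the Jones--Wolff theorem \cite{JW}. Akman, Lewis, and Vogel \cite{ALV1,ALV2} proved it for $p>n$, and for $p=n$ under a uniform lower bound for the capacity density. They conjectured in \cite{ALV1} that this bound is superfluous, and Theorem \ref{thmConf} confirms it. Their further conjecture about exponents slightly smaller than $n$ is not settled here.

Uniform perfectness enters when we want to replace $p$-cone points by ordinary ones.

\begin{cor}\label{corUP}
Let $G\subset\R^n$ be a bounded domain and let $E\subset G$ be a uniformly perfect compact set such that $G\setminus E$ is connected. Then the equilibrium measure for the conformal capacity of $(G,E)$ is the sum of a measure equivalent to $\Hn$ on the cone points of $G\setminus E$ in $E$ and a measure carried by an $\Hn$-null set.
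\end{cor}

The main idea is the following. Let $F\subset E$ be a compact set with $u\le C\,d(\cdot,F)$. We have no information about $E\setminus F$, and so we discard it and replace $u$ by the largest subsolution $w$ below the distance function $d(\cdot,F)$. Outside $F$, the measure of $w$ lives where $w$ touches the obstacle, and there both the gradient of $w$ and the curvature of its level sets are under control. This permits an integration by parts which is not available for $u$. The obstacle problem plays the role of the domain modification of Jones and Wolff \cite{JW}. A linear device of similar spirit, spreading the mass outside $F$ over Whitney balls, appears in Badger and Jain \cite[Lemma 2.3]{BJ}.

\section{Preliminary results}

In this section we collect the facts from nonlinear potential theory that we need, and we prove three lemmas about subsolutions.

We write $B_r=B^n(0,r)$, $y=(y',y_n)\in\R^{n-1}\times\R$, $t^\pm=\max\{\pm t,0\}$, and $V(v)=|\nabla v|^{p-2}\nabla v$. The measure $\Hn$ is normalized to agree with surface area. Integrals with no measure indicated are Lebesgue integrals. The positive constants $C$ and $c$ may depend on the objects fixed in an argument, but not on the running parameters. Throughout, $\eta$ is a smooth non-decreasing function with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$.

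The capacity $\capa_p(B,K)$ is the infimum of $\int|\nabla\varphi|^p$ over all $\varphi\in C_0^\infty(B)$ with $\varphi\ge1$ on $K$. A cutoff function and the Poincar\'e inequality show that
\begin{equation}\label{capMono}
\capa_p(y,E,s)\le C(n,p,r/s)\,\capa_p(x,E,r)\quad\text{if }\Bbn(y,s)\subset\Bbn(x,r).
\end{equation}

\begin{nonsec}{\bf Subsolutions.}
Let $\SH(G)$ be the class of non-negative $v\in W^{1,p}_{\rm loc}(G)$ for which $\mu_v=\dv V(v)$ is a non-negative measure. We refer to \cite{HKM} for the following facts. The class is closed under maxima. A function $v\in\SH(G)$ is locally bounded, and its representative $v(x)=\operatorname{ess\,lim\,sup}_{y\to x}v(y)$, which we always use, is quasicontinuous. Sets of $p$-capacity zero are null sets for $\mu_v$ and for $\Hn$. Formula \eqref{riesz} holds for all bounded quasicontinuous $\varphi\in W^{1,p}$ with compact support. A potential of $(G,E)$ belongs to $\SH(G)$ and vanishes quasi-everywhere on $E$.

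Put $M_v(x,r)=\sup_{B^n(x,r)}v$. For $0\le\varphi\in C_0^\infty(G)$ and $\Bbn(x,2r)\subset G$,
\begin{equation}\label{cacc}
\int\varphi^p|\nabla v|^p\le C\int v^p|\nabla\varphi|^p,\qquad
M_v(x,r)^p\le Cr^{-n}\int_{B^n(x,2r)}v^p .
\end{equation}
We test \eqref{riesz} with $\varphi^p$ and apply H\"older's inequality and \eqref{cacc}. For every closed set $E$ this gives
\begin{equation}\label{massCap}
\mu_v(E\cap\Bbn(x,r))\le C\,r^{n-1}\Big(\frac{M_v(x,2r)}{r}\Big)^{p-1}\capa_p(x,E,r).
\end{equation}
By \cite{DB,Tol}, there is $\gamma=\gamma(n,p)>0$ such that
\begin{equation}\label{C1a}
\|v\|_{C^{1,\gamma}(B_1)}\le C\quad\text{if }v\in W^{1,p}(B_2),\ |v|\le1,\text{ and }|\dv V(v)|\le1 .
\end{equation}
We shall also use the elementary inequality
\begin{equation}\label{mono}
(V(v)-V(w))\cdot\nabla(v-w)\ge c\,(|\nabla v|+|\nabla w|)^{p-2}|\nabla(v-w)|^2 .
\end{equation}
\end{nonsec}

\begin{nonsec}{\bf Differentiation of measures.}
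Let $F$ be compact, $\Hn(F)<\infty$, and $m=\Hn|_F$. If $\tau$ is a finite signed measure, then for $m$-almost every $x$ there is a number $k_\tau(x)$ such that
\begin{equation}\label{diff}
|\tau-k_\tau(x)\,m|(B^n(x,r))=o(r^{n-1})\quad\text{as }r\to0 .
\end{equation}
If $|\tau|(F)=0$, then $k_\tau=0$ almost everywhere. This follows from the Lebesgue--Besicovitch theorem, because $\Theta(m,x)<\infty$ for $m$-almost every $x$ \cite[Chapters 2 and 6]{Mat}.
\end{nonsec}

\begin{lemma}\label{conv}
(1) A locally uniformly bounded sequence $v_j\in\SH(G)$ has a subsequence converging in $L^p_{\rm loc}(G)$ to a function $v$. If $\mu_{v_j}\to0$ on the compact subsets of an open set $D\subset G$, then the subsequence converges in $W^{1,p}_{\rm loc}(D)$ and $v$ is $p$-harmonic in $D$.

(2) Let $B$ be a bounded open set, let $f_j\to v$ in $W^{1,p}(B)$, and let $v$ be $p$-harmonic in the open sets $D_j\subset B$. If $v_j\in f_j+W_0^{1,p}(D_j)$ is $p$-harmonic in $D_j$, then $v_j\to v$ in $W^{1,p}(B)$.
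\end{lemma}

\begin{proof}
(1) By \eqref{cacc}, a subsequence converges weakly in $W^{1,p}_{\rm loc}$ and strongly in $L^p_{\rm loc}$. For $0\le\varphi\in C_0^\infty(D)$, the test functions $\varphi(v_j-v)$ show that $\int\varphi V(v_j)\cdot\nabla(v_j-v)\to0$. The same is true with $V(v)$ in place of $V(v_j)$, and the claim follows from \eqref{mono}.

(2) We have $\|\nabla v_j\|_p\le\|\nabla f_j\|_p$ and
\[
\int_B(V(v_j)-V(v))\cdot\nabla(v_j-v)=\int_B(V(v_j)-V(v))\cdot\nabla(f_j-v)\to0 .
\]
Now apply \eqref{mono}, and the Poincar\'e inequality to $v_j-f_j$.
\end{proof}

The next lemma is a form of Kato's inequality; compare \cite{BP} for $p=2$.

\begin{lemma}\label{kato}
Let $v\in\SH(G)$ and $v\le w$. Suppose either that $w\in\SH(G)$ and $\lambda=\mu_w$, or that $w$ is locally Lipschitz and $\dv V(w)\le\lambda$ for a measure $\lambda$ with locally bounded density. Then $\mu_v\le\lambda$ on the set $\{v=w\}$.
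\end{lemma}

\begin{proof}
Let $0\le\varphi\in C_0^\infty(G)$ and $\chi_t=(1-(w-v)/t)^+$. By \eqref{mono},
\[
\int\varphi\chi_t\,d(\lambda-\mu_v)\ge-\int(V(w)-V(v))\cdot\nabla(\varphi\chi_t)\ge-\int\chi_t\,(V(w)-V(v))\cdot\nabla\varphi .
\]
As $t\to0$, the function $\chi_t$ tends to the characteristic function of $\{v=w\}$. The right side tends to $0$, since $\nabla v=\nabla w$ almost everywhere on this set.
\end{proof}

The following converse of \eqref{massCap} requires no lower bound for the capacity density.

\begin{lemma}\label{growth}
If $v\in\SH(G)$ and $v(x)=0$, then
\[
\limsup_{r\to0}\frac{M_v(x,r)}{r}\le C(n,p)\,\Theta(\mu_v,x)^{1/(p-1)} .
\]
\end{lemma}

\begin{proof}
Write $M(r)=M_v(x,r)$ and $W(r)=\int_0^r\big(t^{p-n}\mu_v(B^n(x,t))\big)^{1/(p-1)}\,dt/t$. We claim that
\begin{equation}\label{step}
M(r)\le\tfrac18M(4r)+C(n,p)\,W(4r)\quad\text{if }\Bbn(x,4r)\subset G .
\end{equation}
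If not, there are $v_j\in\SH(B_4)$ with $v_j(0)=0$ such that the corresponding quantities at the origin satisfy $M_j(4)=1$, $M_j(1)>1/8$, and $W_j(4)\to0$. By Lemma \ref{conv}(1) a subsequence converges to a non-negative $p$-harmonic function $v_0$ in $B_4$. By \eqref{cacc} this function is not identically zero, and so $v_0(0)>0$ by Harnack's inequality.

If $p>n$, the functions $v_j$ are equicontinuous near $0$, and we have a contradiction. If $p\le n$, we use the theorem of Kilpel\"ainen and Mal\'y \cite[Thm 1.6]{KM}: a non-negative $p$-superharmonic function $z$ in $B_{3s}$ satisfies $z(0)\le C_0(\inf_{B_s}z+W(2s))$, where $W$ is formed with the measure $-\dv V(z)$ and $C_0=C_0(n,p)>1$. For $z=M_j(3s)-v_j$ this reads
\[
M_j(s)\le(1-1/C_0)M_j(3s)+W_j(2s).
\]
Hence $v_0\le(1-1/C_0)^k$ in $B_{3^{-k}}$ for all $k$, again a contradiction. This proves \eqref{step}.

By \eqref{step}, $M(r)/r\le\frac12M(4r)/(4r)+CW(4r)/r$. Since $\limsup_{r\to0}W(r)/r\le\Theta(\mu_v,x)^{1/(p-1)}$, the lemma follows by iteration.
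\end{proof}

\section{Obstacle problem and curvature of level sets}\label{secObst}

In this section we replace a subsolution by a more regular one and derive the identity on which Theorems \ref{thmRect} and \ref{thmConf} rest.

\begin{nonsec}{\bf The obstacle.}\label{setup}
Let $\omega$ be a smooth, positive, non-decreasing, concave function on $(0,\infty)$ with $\omega=1$ on $[1,\infty)$, and let $\psi(t)=\int_0^t\omega$. Then
\[
t\omega'(t)\le\omega(t),\qquad \omega(2t)\le2\omega(t),\qquad t\omega(t)/2\le\psi(t)\le t\omega(t).
\]
Let $F\subset B_1$ be compact and non-empty, put $\delta(y)=d(y,F)$, and suppose that
\[
u\in\SH(B_3),\qquad u\le C\psi(\delta)\ \text{ in }B_3 .
\]
The convex function $\psi_0(y)=\psi((|y|-1)^+)$ belongs to $\SH(\R^n)$, and $\psi_0\le\psi(\delta)$. Choose $c_0>0$ so small that $c_0u\le\psi(\delta)$ in $B_3$ and $c_0u\le\psi_0$ in $B_3\setminus B_2$. Define $u_0=\max\{c_0u,\psi_0\}$ in $B_3$ and $u_0=\psi_0$ elsewhere. Then
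\begin{equation}\label{u0}
u_0\in\SH(\R^n),\qquad u_0=c_0u\ \text{ in }B_1,\qquad |y|-2\le u_0\le\psi(\delta).
\end{equation}
\end{nonsec}

For a function $w$ we write $g=|\nabla w|$. Where $g>0$, we put
\[
\nu=\frac{\nabla w}{g},\qquad S=\frac{\Pi\,\nabla^2w\,\Pi}{g},\qquad b=\frac{\Pi\,\nabla^2w\,\nu}{g},\qquad H=\tr S=\dv\nu,
\]
where $\Pi$ is the orthogonal projection onto $\nu^\perp$. Thus $S$ is the second fundamental form of a level set of $w$ and $H$ is its mean curvature. With the Hilbert--Schmidt norm we have $H^2\le(n-1)|S|^2$.

\begin{lemma}\label{obst}
In the situation of \ref{setup} there are $R>3$ and a Lipschitz function $w\in\SH(B_{2R})$ with $u_0\le w\le\psi(\delta)$ and with the following properties.
\begin{enumerate}
\item $w\in C^1(B_{2R}\setminus F)$ and $g\le C\omega(\delta)$. Moreover, $g\ge1/2$ in $B_{2R}\setminus B_R$.
\item In $B_{2R}\setminus F$ we have $\mu_w=f\,dy$ with $0\le f\le C\omega(\delta)^{p-1}/\delta$.
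\item $w\in W^{2,2}_{\rm loc}(U)$, where $U=\{y\in B_{2R}\setminus F: g(y)>0\}$.
\item Almost everywhere in $\{f>0\}$ we have $g=\omega(\delta)$ and $wH\le(n-1)g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w$ minimize $\int_{B_{4R}}|\nabla w|^p$ among all $w\in\psi(\delta)+W_0^{1,p}(B_{4R})$ with $w\le\psi(\delta)$. By the theory of the obstacle problem \cite[Chapter 3]{HKM}, $w$ is a continuous subsolution, it is $p$-harmonic in $\{w<\psi(\delta)\}$, and it majorizes every subsolution in $W^{1,p}(B_{4R})$ which lies below $\psi(\delta)$. In particular, $w\ge u_0$.

Outside $F$ we have $|\nabla\delta|=1$ almost everywhere and $\Delta\delta\le(n-1)/\delta$ in the sense of distributions. Hence
\[
\dv V(\psi(\delta))=\dv\big(\omega(\delta)^{p-1}\nabla\delta\big)\le(n+p-2)\,\omega(\delta)^{p-1}/\delta ,
\]
and (2) follows from Lemma \ref{kato}. We apply \eqref{C1a}, after rescaling, in the balls $B^n(y,\delta(y)/2)$, $|y|\le2R$. It shows that $w$ is $C^{1,\gamma}$ outside $F$ and that $g\le C\omega(\delta)$, with constants independent of $R$. Since $w=0$ on $F$, the function $w$ is Lipschitz. Furthermore, $|y|-2\le w\le|y|+1$. As $R\to\infty$, the functions $w(Rz)/R$ therefore tend to $|z|$ uniformly, and hence in $C^1$, on $1\le|z|\le2$. This gives (1) for a large $R$. The equation $\dv V(w)=f$ is locally uniformly elliptic in $U$, and (3) follows by difference quotients.

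We have $f=0$ outside the contact set $\{w=\psi(\delta)\}$. Let $y\notin F$ be a contact point and let $x\in F$ be nearest to $y$. The function $\psi(|\cdot-x|)$ lies above $w$ and touches it at $y$. Thus $\nu(y)=(y-x)/\delta(y)$ and $g(y)=\omega(\delta(y))$, so that $y\in U$. At almost every point of $U$ the function $w$ has a second order Taylor expansion in the $L^2$ sense \cite[Thm 3.4.2]{Z}. If $y$ is such a point, then $\nabla^2w\le\nabla^2\psi(|\cdot-x|)$ at $y$. Taking the trace over $\nu^\perp$ we get $H\le(n-1)/\delta$. Since $w=\psi(\delta)\le\delta g$, this proves (4).
\end{proof}

\begin{nonsec}{\bf A vector field.}
Let $w$ be as in Lemma \ref{obst}, write $V=V(w)$, and put $f=g=0$ on $F$. We fix $\varphi\in C_0^\infty(B_{2R})$ with $0\le\varphi\le1$ and $\varphi=1$ in $B_R$. For a function $\Phi\in C^2[0,\infty)$ which vanishes near $0$ we set $a(s)=s^{p-1}\Phi'(s)/(p-1)$ and
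\[
X=\Phi(g)\,V+w\,a(g)\,(H\nu-b)\quad\text{in }U,
\]
with $X=0$ elsewhere. Below, $\Phi$, $a$, and their derivatives are evaluated at $g$.

When $f=0$, the next lemma expresses the known fact that suitable functions of $|\nabla w|$ are subsolutions of the linearized equation. This was used for square function estimates in \cite{LV,HLMN} and, with the function $\log|\nabla w|$, for dimension estimates in \cite{LNV,ALV1}. See \cite{AFM} for a formulation by level sets. What matters here is the exact form of the terms containing $f$.
\end{nonsec}

\begin{lemma}\label{ident}
In $B_{2R}\setminus F$ we have, in the sense of distributions,
\begin{align}
\dv(\Phi V)&=\Big(\Phi+\frac{g\Phi'}{p-1}\Big)f-agH,\label{id1}\\
\dv X&=\Big(\Phi+\frac{g\Phi'}{p-1}+\frac{g^{2-p}a'}{p-1}\,wH\Big)f-wQ,\label{id2}
\end{align}
where
\begin{equation}\label{Q}
Q=a\big(|S|^2+(p-1)|b|^2\big)+\frac{g^p\Phi''}{p-1}\Big(|b|^2+\frac{H^2}{p-1}\Big).
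\end{equation}
\end{lemma}

\begin{proof}
All terms vanish near a point where $g=0$, and so it suffices to work in $U$. There $\nu$ and $g$ are continuous and belong to $W^{1,2}_{\rm loc}$. From $\nabla g=\nabla^2w\,\nu$ and $f=\dv(g^{p-1}\nu)$ we obtain
\begin{equation}\label{gnu}
\nabla g=g_\nu\nu+gb,\qquad g_\nu=\frac{g^{2-p}f-gH}{p-1}.
\end{equation}
Since $\dv(\Phi V)=\Phi f+\Phi'g^{p-1}g_\nu$, this gives \eqref{id1}.

Every smooth vector field $Y$ satisfies $\dv((\dv Y)Y-(DY)Y)=(\dv Y)^2-\tr((DY)^2)$. By mollification this holds for $Y=\nu$. As $D\nu=\Pi\nabla^2w/g$, it becomes
\[
\dv(H\nu-b)=H^2-|S|^2 .
\]
The field $H\nu-b$ is locally in $L^2$ and its divergence is locally in $L^1$. We may therefore multiply it by the continuous $W^{1,2}_{\rm loc}$ function $wa(g)$ and use the product rule:
\[
\dv\big(wa(H\nu-b)\big)=agH+wa(H^2-|S|^2)+wa'(Hg_\nu-g|b|^2).
\]
We add \eqref{id1} and insert \eqref{gnu}. The result is \eqref{id2} with
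\[
Q=a|S|^2+ga'|b|^2+\Big(\frac{ga'}{p-1}-a\Big)H^2 .
\]
This agrees with \eqref{Q}, because $ga'=(p-1)a+g^p\Phi''/(p-1)$.
\end{proof}

We use the identity twice. The first application is valid for all $p$. For $\sigma>0$, let $X_\sigma$ be the field which corresponds to $\Phi_\sigma(s)=((s-\sigma)^+)^3$.

\begin{proposition}\label{square}
Suppose that $\omega\equiv1$. Then for every $\sigma>0$
\begin{equation}\label{sq}
\int_{B_R\cap\{g>\sigma\}}w\,|\nabla^2w|^2<\infty .
\end{equation}
Moreover, $X_\sigma\in L^2(B_R)$, and the distributional divergence of $X_\sigma$ in the whole ball $B_R$ is a finite signed measure.
\end{proposition}

\begin{proof}
Write $X=X_\sigma$ and $\Phi=\Phi_\sigma$, and let $q$ denote the right side of \eqref{id2}, with $q=0$ outside $U$. Note that $w>0$ in $U$. We have $a'\ge0$ and $Q\ge0$, and so Lemma \ref{obst}(4) gives
\begin{equation}\label{qBound}
0\le wQ\le Cf-q .
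\end{equation}
Let $\zeta\in C_0^\infty(B_{2R})$ and $|\zeta|\le\varphi$. For $t>0$ the function $\zeta\eta(w/t)$ vanishes near $F$. Hence \eqref{id2} yields
\begin{equation}\label{parts}
-\int\eta(w/t)\,X\cdot\nabla\zeta=\int\zeta\,\eta(w/t)\,q+J_t,
\end{equation}
where, with $\xi(s)=s\eta'(s)$,
\[
J_t=\frac1t\int\zeta\,\eta'(w/t)\,\Phi g^p+\int\zeta\,\xi(w/t)\,agH .
\]
By \eqref{id1}, the last integral equals
\[
\int\zeta\,\xi(w/t)\Big(\Phi+\frac{g\Phi'}{p-1}\Big)f+\int\Phi V\cdot\nabla\big(\zeta\,\xi(w/t)\big).
\]
Since $g$ is bounded, it follows that
\[
|J_t|\le C\int\varphi f+\frac Ct\int_{\{w<2t\}}\varphi g^p+C\int_{\{0<w<2t\}}|\nabla\zeta| .
\]
The first term is at most $C\int\varphi\,d\mu_w$, and the third one tends to $0$ with $t$. The second one is bounded, because the test function $\varphi(1-w/2t)^+$ gives
\[
\frac1{2t}\int_{\{w<2t\}}\varphi g^p\le\int\varphi\,d\mu_w+\int|V||\nabla\varphi| .
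\]
Thus $\limsup_{t\to0}|J_t|\le C$, with $C$ independent of $\zeta$.

First take $\zeta=\varphi$. The support of $\nabla\varphi$ is a compact subset of $U$, so the left side of \eqref{parts} is bounded. Therefore $\int\varphi\eta(w/t)(Cf-q)$ stays bounded as $t\to0$. By \eqref{qBound} and monotone convergence, $q$ and $wQ$ are integrable over $B_R$. On $\{g>2\sigma\}$ we have $Q\ge c(|S|^2+|b|^2)$, and \eqref{gnu} gives
\[
|\nabla^2w|^2=g^2|S|^2+2g^2|b|^2+g_\nu^2\le C(Q+f^2).
\]
Since $wf\le C$ by Lemma \ref{obst}(2) and $\sigma$ is arbitrary, we obtain \eqref{sq}. It implies that $X\in L^2(B_R)$.

Finally, take any $\zeta\in C_0^\infty(B_R)$ with $|\zeta|\le1$ and let $t\to0$ in \eqref{parts}. We get $|\int X\cdot\nabla\zeta|\le C$, which is the last claim.
\end{proof}

In the second application the obstacle is flatter than the distance function.

\begin{proposition}\label{flatNull}
If $p\ge n$ and $\omega(0+)=0$ in \ref{setup}, then $\mu_u(F)=0$.
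\end{proposition}

\begin{proof}
Choose a smooth function $\Psi$ with $0\le\Psi''\le1$, $\Psi(t)=0$ for $t\le-1$, and $\Psi(t)=t$ for $t\ge1$. For $L\ge2$ let $\Phi(s)=\Psi(L+\log s)$. Then
\[
0\le g\Phi'\le1,\qquad 0\le ga'\le g^{p-2},\qquad \frac{g^p\Phi''}{p-1}\ge-a .
\]
Because $p\ge n$, formula \eqref{Q} shows that
\[
Q\ge a\Big(|S|^2-\frac{H^2}{p-1}+(p-2)|b|^2\Big)\ge0 .
\]
Where $f>0$ we have $g\le1$, hence $\Phi\le L$, and $wH\le(n-1)g$. Thus $\dv X\le(L+2)f$ outside $F$. Since $g\le C\omega(\delta)$ and $\omega(0+)=0$, the field $X$ vanishes in a neighborhood of $F$, and so the inequality holds in all of $B_{2R}$.

On the support of $\nabla\varphi$ we have $g\ge1/2$. There $X=LV+X^0$ with an integrable field $X^0$ which does not depend on $L$. Consequently,
\[
L\Big(\mu_w(F)+\int\varphi f\Big)-\int X^0\cdot\nabla\varphi=-\int X\cdot\nabla\varphi\le(L+2)\int\varphi f .
\]
We divide by $L$ and let $L\to\infty$ to get $\mu_w(F)=0$. Since $c_0u\le w$ in $B_1$ and both functions vanish on $F$, Lemma \ref{kato} gives $\mu_u(F)=0$.
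\end{proof}

\section{Blow-ups and rectifiability}\label{secRect}

In this section we prove Theorem \ref{thmRect}. The estimate \eqref{sq} will show that the blow-ups of $w$ are piecewise affine. This alone does not suffice, because their slopes might drift to zero along some scales. We exclude the drift by differentiating the measures $\dv X_\sigma$.

\begin{nonsec}{\bf Reduction to compact pieces.}\label{pieces}
Let $u$ be a potential of $(G,E)$. We call a non-empty compact set $F\subset\Reg(u)$ a \emph{piece} if $\Hn(F)<\infty$ and if, after a similarity transformation,
\[
F\subset B_1,\qquad \overline{B}_3\subset G,\qquad u\le C\,d(\cdot,F)\ \text{ in }B_3 .
\]
A non-empty compact subset of a piece is a piece. For $\Hn$-almost every $x\in\Reg(u)$ we have $u(x)=0$, and then $u(y)=O(|y-x|)$ by Lemma \ref{growth}. Since $\Hn$ is $\sigma$-finite on $\Reg(u)$, countably many pieces cover $\Reg(u)$ up to an $\Hn$-null set.
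\end{nonsec}

Fix a piece $F$, let $m=\Hn|_F$, and let $w$ be given by Lemma \ref{obst} with $\omega\equiv1$. At every $x\in F$ we have $\limsup_{r\to0}M_u(x,r)/r>0$ by \eqref{massCap}. The same is true for $w\ge c_0u$, and so $\Theta(\mu_w,x)>0$ by Lemma \ref{growth}. We now apply \eqref{diff} and Proposition \ref{square}. For $m$-almost every $x$ there are numbers $k_0>0$ and $k_\sigma$ such that
\begin{equation}\label{good1}
|\mu_w-k_0m|(B^n(x,r))=o(r^{n-1})
\end{equation}
and, for all rational $\sigma>0$,
\begin{equation}\label{good2}
|\dv X_\sigma-k_\sigma\mu_w|(B^n(x,r))+\int_{B^n(x,r)\cap\{g>\sigma\}}w|\nabla^2w|^2=o(r^{n-1}).
\end{equation}
Fix such a point $x$. The functions $w_r(y)=w(x+ry)/r$ are uniformly Lipschitz and vanish at the origin. Every sequence of radii tending to $0$ thus has a subsequence $r_j$ for which $w_{r_j}$ converges locally uniformly in $\R^n$. We call the limit a \emph{blow-up}.

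\begin{lemma}\label{blow}
Let $v=\lim w_{r_j}$ be a blow-up. Then $\mu_{w_{r_j}}\to\mu_v$ weakly, and
\[
\mu_v=\sum_i\alpha_i^{p-1}\,\Hn|_{P_i},
\]
where the sum has at most two terms, $\alpha_i>0$, and the $P_i$ are parallel, possibly equal, hyperplanes. The number
\[
\lambda(v)=\sum_{i:\,0\in P_i}\alpha_i^{p-1}
\]
belongs to a finite set $\Lambda$ which does not depend on the blow-up.
\end{lemma}

\begin{proof}
Since $w\le\delta$, a compact subset of $\{v>0\}$ stays at a positive distance from the sets $(F-x)/r_j$ for large $j$. By Lemma \ref{obst}(2) and \eqref{C1a}, the convergence holds in $C^1_{\rm loc}(\{v>0\})$. By \eqref{good2}, $\nabla^2w_{r_j}\to0$ in $L^2_{\rm loc}$ on the open set where $v>0$ and $\nabla v\ne0$. Hence the continuous field $\nabla v$ is constant on each component $D$ of $\{v>0\}$.

The boundary of $D$ is non-empty, because $v(0)=0$. The affine function $v|_D$ is positive in $D$ and vanishes on $\partial D$, and therefore $D$ is a half-space. At most two half-spaces can be pairwise disjoint, and then their boundaries are parallel. Let $P_i$ be these boundaries and $\alpha_i$ the corresponding values of $|\nabla v|$. The formula for $\mu_v$ follows.

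In the interior of $\{v=0\}$ we have $\nabla w_{r_j}\to0$ in $L^p_{\rm loc}$ by \eqref{cacc}. Thus the bounded fields $\nabla w_{r_j}$ converge to $\nabla v$ locally in measure in $\R^n$. This gives $\mu_{w_{r_j}}\to\mu_v$. The second term of $X_\sigma$ is bounded by $Cw|\nabla^2w|$ and vanishes where $g\le\sigma$. So by \eqref{good2},
\[
X_\sigma(x+r_j\,\cdot)\to\Phi_\sigma(|\nabla v|)V(v)\quad\text{in }L^1_{\rm loc}(\R^n),
\]
and the divergence of the limit is $k_\sigma\mu_v$. In other words,
\[
\sum_i\big(\Phi_\sigma(\alpha_i)-k_\sigma\big)\alpha_i^{p-1}\,\Hn|_{P_i}=0 .
\]

Suppose that $\lambda(v)>0$. Let $\pi$ be the probability measure on $(0,\infty)$ obtained by placing the mass $\alpha_i^{p-1}/\lambda(v)$ at $\alpha_i$ for each $i$ with $0\in P_i$. The last formula shows that $\int\Phi_\sigma\,d\pi=k_\sigma$ for all rational $\sigma>0$. The left side is a continuous function of $\sigma$ whose fourth distributional derivative is $6\pi$. Hence $\pi$ does not depend on the blow-up. Since $\lambda(v)$ is a sum of at most two numbers $\alpha^{p-1}$ with $\alpha$ in the support of $\pi$, it takes only finitely many values.
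\end{proof}

\begin{lemma}\label{flat}
There is $\lambda_0>0$ such that every blow-up $v$ satisfies $\mu_v=\lambda_0\Hn|_P$ for some hyperplane $P$ through the origin.
\end{lemma}

\begin{proof}
Let $\phi(y)=c((1-|y|^2)^+)^2$, normalized so that its integral over a hyperplane through the origin is $1$. The function
\[
\theta(r)=r^{1-n}\int\phi\Big(\frac{y-x}{r}\Big)\,d\mu_w(y)
\]
is $C^1$, and it is bounded for small $r$ by \eqref{massCap}. For a blow-up $v=\lim w_{r_j}$ put $s_i=d(0,P_i)$. The function formed in the same way from $\mu_v$ at the origin is
\[
\theta_v(t)=\sum_i\alpha_i^{p-1}\big((1-s_i^2/t^2)^+\big)^{(n+3)/2}.
\]
By weak convergence, $\theta(tr_j)\to\theta_v(t)$ for all $t>0$, and $r_j\theta'(r_j)\to\theta_v'(1)$.

Suppose that $\theta$ has no limit at $0$. Choose $\lambda\notin\Lambda$ strictly between its lower and upper limits. There are $r_j\to0$ with $\theta(r_j)=\lambda$ and $\theta'(r_j)\le0$. A blow-up $v$ along these radii has $\theta_v(1)=\lambda$ and $\theta_v'(1)\le0$. The inequality means that no $s_i$ lies in $(0,1)$. But then $\lambda=\theta_v(1)=\lambda(v)\in\Lambda$, a contradiction.

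Thus $\lambda_0=\lim_{r\to0}\theta(r)$ exists, and it is positive because $\Theta(\mu_w,x)>0$. Every blow-up satisfies $\theta_v\equiv\lambda_0$, which forces all $s_i$ to be zero.
\end{proof}

\begin{nonsec}{\bf Proof of Theorem \ref{thmRect}.}
Let $F$ be a piece. By \eqref{good1} and Lemmas \ref{blow} and \ref{flat}, at $m$-almost every point the measure $m$ has a positive and finite $(n-1)$-dimensional density, and each of its tangent measures is a multiple of $\Hn$ on a hyperplane. By the Marstrand--Mattila criterion \cite[Thm 16.7]{Mat}, these two properties imply that $F$ is rectifiable. So is $\Reg(u)$, by \ref{pieces}. If $T$ is as in the theorem, then $\mu_u$ vanishes on $T\cap\{\Theta=0\}$ and on $T\cap\{\Theta=\infty\}$, and $\mu_u|_T$ is carried by $\Reg(u)$.
\hfill$\square$
\end{nonsec}

\section{Linear asymptotics and upper estimate of capacity}

We now return from $w$ to the potential $u$ and show that almost every point of $\Reg(u)$ is a $p$-cone point. For a fixed point $x$ we write $u_r(y)=u(x+ry)/r$.

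\begin{lemma}\label{linear}
Let $u$ be a potential of $(G,E)$. For $\Hn$-almost every $x\in\Reg(u)$ there are a unit vector $e$ and numbers $\alpha>0$, $\beta\ge0$ with the following properties.
\begin{enumerate}
\item The convergence \eqref{asympt} holds, and it holds in $W^{1,p}_{\rm loc}$ outside the hyperplane $e^\perp$.
\item The density of $\mu_u|_{\Reg(u)}$ with respect to $\Hn$ at $x$ is $\alpha^{p-1}+\beta^{p-1}$.
\item For some $r_0>0$,
\[
\int_0^{r_0}\frac{\mu_u(B^n(x+re,r/2))}{r^{n-1}}\,\frac{dr}{r}<\infty .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{thmRect} it suffices to consider a piece $F$ which lies on the graph $\Gamma=\{y_n=A(y')\}$ of a $C^1$ function $A$ with bounded gradient. The claims are local. Replacing $u$ by $u_0/c_0$ from \eqref{u0}, we may assume that $u\in\SH(\R^n)$ and $u\le C\delta$ in $\R^n$. Let $m=\Hn|_F$.

We first isolate the part of the measure which comes from the upper side of $\Gamma$. Put $\rho(y')=\delta(y',A(y'))$ and
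\[
\chi_t(y)=\eta\Big(\frac{y_n-A(y')}{t+\rho(y')}\Big),\quad 0<t<1,\qquad \chi=\lim_{t\to0}\chi_t .
\]
The function $\rho$ is Lipschitz. By the $5r$-covering theorem, the unit ball of $\R^{n-1}$ is covered by balls of radii $r_i$ such that $\sum r_i^{n-1}\le C$ and $t+\rho$ is comparable to $r_i$ on the $i$th ball. Above this ball $|\nabla\chi_t|\le C/r_i$, and the support of $\nabla\chi_t$ lies in a ball of radius $Cr_i$ centered on $F$. The integral of $|V(u)|$ over the latter ball is at most $Cr_i^n$, by \eqref{cacc}. Hence $\int_{B_1}|V(u)||\nabla\chi_t|\le C$. Since $\dv(\chi_tV(u))=\chi_t\mu_u+V(u)\cdot\nabla\chi_t$, we conclude that $\mu^+=\dv(\chi V(u))$ is a finite signed measure in $B_1$.

Let $x$ be a density point of $F$ in $\Gamma$ at which \eqref{diff} holds for $\mu_u$ and $\mu^+$, with the numbers $k$ and $k^+$. Then $k>0$, because $x\in\Reg(u)$. Let $e$ be the upward unit normal of $\Gamma$ at $x$ and let $P=e^\perp$. As $r\to0$,
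\begin{equation}\label{twoLimits}
\dv V(u_r)\to k\,\Hn|_P,\qquad \dv\big(\chi(x+r\,\cdot)V(u_r)\big)\to k^+\Hn|_P .
\end{equation}
Moreover, $\rho(y')=o(|y'-x'|)$. Therefore $\delta(x+ry)/r\to|y\cdot e|$, and outside $P$ the functions $\chi(x+r\,\cdot)$ tend to the characteristic function of $\{y\cdot e>0\}$.

By Lemma \ref{conv}(1), every sequence of radii tending to $0$ has a subsequence along which $u_r\to v$ in $L^p_{\rm loc}(\R^n)$ and in $W^{1,p}_{\rm loc}(\R^n\setminus P)$. The limit is $p$-harmonic outside $P$, and $0\le v\le C|y\cdot e|$. The odd reflection of $v$ from either side of $P$ is $p$-harmonic in $\R^n$ and has linear growth. By \eqref{C1a} in large balls, its gradient is constant. Thus $v=\alpha(y\cdot e)^++\beta(y\cdot e)^-$ with $\alpha,\beta\ge0$.

The fields $V(u_r)$ are locally bounded in $L^{p/(p-1)}$, and so they tend to $V(v)$ in $L^1_{\rm loc}(\R^n)$ along the subsequence. Now \eqref{twoLimits} gives $\alpha^{p-1}+\beta^{p-1}=k$ and $\alpha^{p-1}=k^+$. Hence $v$ does not depend on the subsequence. After replacing $e$ by $-e$ if necessary, we have $\alpha>0$. This proves (1) and (2).

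For (3), let $K(x)=\{y\in B_1: 0<|y-x|\le6\,d(y,\Gamma)\}$. Since $m(B^n(y,s))\le Cs^{n-1}$ for all balls, Fubini's theorem gives
\[
\int_F\int_{K(x)}|y-x|^{1-n}\,d\mu_u(y)\,dm(x)\le C\mu_u(B_1).
\]
So the inner integral is finite for almost every $x$. For small $r$ the ball $B^n(x+re,r/2)$ lies in $K(x)\cap B^n(x,3r/2)$, and (3) follows by another application of Fubini's theorem.
\end{proof}

The next lemma reverses \eqref{massCap} in those balls where $u$ is close to a positive affine function.

\begin{lemma}\label{capUpper}
If $x$ and $e$ are as in Lemma \ref{linear}, then for all small $r$
\[
\capa_p(x+re,E,r/8)\le C\,r^{1-n}\mu_u(B^n(x+re,r/2)).
\]
In particular, $x\in C_p(E)$.
\end{lemma}

\begin{proof}
We may assume that $\alpha=1$. Let $B=B^n(e,1/2)$, $B'=B^n(e,1/4)$, and $\kappa=\mu_{u_r}(B)=r^{1-n}\mu_u(B^n(x+re,r/2))$. Let $h\in u_r+W_0^{1,p}(B)$ be $p$-harmonic in $B$ and put $z=h-u_r$. The comparison principle gives $0\le z\le C$. By Lemma \ref{conv}(2) and \eqref{C1a}, $h\to y\cdot e$ in $W^{1,p}(B)$ and in $C^1(\overline{B'})$ as $r\to0$. So for small $r$ we have $h\ge2/3$ and $|\nabla h|\le2$ in $B'$, and the mean value of $z$ over $B'$ is at most $1/12$. Furthermore,
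\[
\int_B(V(h)-V(u_r))\cdot\nabla z=\int_Bz\,d\mu_{u_r}\le C\kappa .
\]

Let $\tau>0$, and let $N$ be equal to $|\nabla z|$ on $B'\cap\{|\nabla z|>\tau\}$ and to $0$ elsewhere. By \eqref{mono} and the bound for $\nabla h$, we have $\int N^p\le C(\tau)\kappa$. For almost every $y\in B'$,
\[
z(y)\le\frac1{12}+C(n)\int_{B'}\frac{|\nabla z(\tilde y)|}{|y-\tilde y|^{n-1}}\,d\tilde y
\le\frac16+C(n)\int_{B'}\frac{N(\tilde y)}{|y-\tilde y|^{n-1}}\,d\tilde y,
\]
provided that $\tau=\tau(n)$ is small. By the inequalities of Young and Chebyshev, the set $B'\cap\{z>1/3\}$ has Lebesgue measure at most $C\kappa$. Hence $\tilde z=\min\{1,(3z-1)^+\}$ satisfies
\[
\int_{B'}\big(\tilde z^p+|\nabla\tilde z|^p\big)\le C\kappa .
\]
Quasi-everywhere on $B'\cap(E-x)/r$ we have $z=h\ge2/3$, and so $\tilde z=1$. The product of $\tilde z$ and a fixed function in $C_0^\infty(B')$ which equals $1$ on $\Bbn(e,1/8)$ gives the bound for the capacity. The last claim follows from Lemma \ref{linear}(3).
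\end{proof}

\section{Cone points and lower estimate of measure}

In this section we prove that $\mu_u$ charges every subset of $C_p(E)$ of positive $\Hn$-measure. As in the classical proof of McMillan's theorem, we build a Lipschitz domain from the cones. Here $E$ may meet this domain, and we have to show that it absorbs only a small part of the measure. We begin with two lemmas which replace the linear theory of harmonic measure.

\begin{lemma}\label{approx}
Let $v_j,v\in\SH(G)$, $v_j\le v$, and $v_j\to v$ in $W^{1,p}_{\rm loc}(G)$. If $\mu_{v_j}(\{v>0\})\to0$, then $\liminf_j\mu_{v_j}(F)\ge\mu_v(F)$ for every compact set $F\subset G$.
\end{lemma}

\begin{proof}
Let $\varphi\in C_0^\infty(G)$, $0\le\varphi\le1$, and $\varphi=1$ on $F$. By Lemma \ref{kato}, $\mu_{v_j}\le\mu_v$ on $\{v=0\}$. Hence
\[
\int\varphi\,d\mu_{v_j}\le\mu_{v_j}(F)+\mu_{v_j}(\{v>0\})+\int_{G\setminus F}\varphi\,d\mu_v ,
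\]
and the left side tends to $\int\varphi\,d\mu_v$.
\end{proof}

\begin{lemma}\label{carleman}
Let $u$ be a positive potential of $(G,E)$ and let $v$ be a potential of $(G,E')$, where $E\subset E'$. If $F\subset E$ is compact and $\mu_v(F)>0$, then $\mu_u(F)>0$.
\end{lemma}

\begin{proof}
Take an open set $B$ with $F\subset B\Subset G$. There are $\phi_j\in C_0^\infty(G\setminus E')$ which tend to $v$ in $W^{1,p}(B)$. The functions $f_j=\min\{\phi_j^+,v\}$ also tend to $v$. Since $u$ is continuous and positive on the support of $\phi_j$, we have $f_j\le C_ju$ for some constants $C_j$.

Let $v_j\in f_j+W_0^{1,p}(B\setminus E')$ be $p$-harmonic in $B\setminus E'$. It is a potential of $(B,E'\cap B)$, so that $\mu_{v_j}(\{v>0\})=0$. By the comparison principle $v_j\le\min\{v,C_ju\}$, and $v_j\to v$ by Lemma \ref{conv}(2). Lemmas \ref{approx} and \ref{kato} now give $0<\mu_{v_j}(F)\le C_j^{p-1}\mu_u(F)$ for large $j$.
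\end{proof}

By \eqref{capMono}, it suffices to use countably many triples $(e,\varepsilon,r_0)$ in \eqref{wiener}. The integrand is upper semicontinuous in $(x,r)$, and so $C_p(E)$ is a Borel set.

\begin{lemma}\label{graph}
Let $T\subset C_p(E)$ be a Borel set with $\Hn(T)>0$. After a rotation, $T$ contains a compact set $F$ with $\Hn(F)>0$ which lies on a Lipschitz graph $\{y_n=A(y')\}$, and on which the integral \eqref{wiener} is bounded for $e=e_n$ and for fixed $\varepsilon$ and $r_0$.
\end{lemma}

\begin{proof}
We may assume that the integral is bounded on $T$ for a single triple, and that $e=e_n$. By the theorem on subsets of finite measure and the upper density theorem \cite[Chapters 8 and 6]{Mat}, there is a compact $F\subset T$ of diameter less than $r_0/2$ such that $m=\Hn|_F$ is non-zero and $m(B^n(y,r))\le Cr^{n-1}$ for all balls. Such a measure satisfies $\int|\varphi|\,dm\le C\int|\nabla\varphi|$ for $\varphi\in C_0^1(\R^n)$ \cite[Section 4.9]{Z}. We apply this to $|\varphi|^p$ and use the inequalities of H\"older and Poincar\'e. The result is
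\[
m(\Bbn(y,r))\le Cr^{n-1}\capa_p(y,E,r).
\]

Let $K=\{y:|y'|<\varepsilon y_n/2\}$. If $y\in x+K$ and $t=y_n-x_n$, then $y\in B^n(x+re,\varepsilon r)$ for $t<r<(1+\varepsilon/2)t$. Hence for $x\in F$
\[
\int_{x+K}|y-x|^{1-n}\,dm(y)\le C\int_0^{r_0}\frac{m(B^n(x+re,\varepsilon r))}{r^{n-1}}\,\frac{dr}{r}\le C .
\]
By Fubini's theorem, the same integral over $x-K$ is finite for $m$-almost every $x$. At such points
\begin{equation}\label{coneDens}
m\big(B^n(x,r)\cap((x+K)\cup(x-K))\big)=o(r^{n-1}).
\end{equation}
A purely unrectifiable set of finite measure has positive upper density in a given double cone at almost all of its points \cite[Cor. 15.16]{Mat}. So $F$ is rectifiable.

Choose a $C^1$ hypersurface $\Gamma$ and a density point $x$ of $F\cap\Gamma$ in $\Gamma$ at which \eqref{coneDens} holds. The tangent plane of $\Gamma$ at $x$ cannot contain the direction $e_n$. Near $x$ the surface is therefore a Lipschitz graph over $\R^{n-1}$, and we replace $F$ by $F\cap\Gamma\cap\Bbn(x,s)$ for a small $s$.
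\end{proof}

We shall use the following theorem of Lewis and Nystr\"om \cite[Thm 1]{LN}. Let $h$ be a positive $p$-harmonic function in a bounded Lipschitz domain, vanishing continuously on a relatively open part of the boundary. Then $\nabla h$ has a finite non-zero nontangential limit at $\Hn$-almost every point of that part.

\begin{proposition}\label{lower}
Let $u$ be a positive potential of $(G,E)$ and let $T\subset C_p(E)$ be a Borel set with $\Hn(T)>0$. Then $T$ contains a compact set $F_1$ with $\Hn(F_1)<\infty$ and $\mu_u(F_1)>0$.
\end{proposition}

\begin{proof}
Take $F$, $A$, $e=e_n$, $\varepsilon$, and $r_0$ from Lemma \ref{graph}. Let $L_0$ be the Lipschitz constant of $A$ and $L=L_0+4/\varepsilon$. After translating and passing to a subset of positive measure, we may assume that $0\in F\subset\{|y'|\le\rho\}$, where $\rho$ is so small that
\[
Z=\{y:|y'|<2\rho,\ |y_n|<10L\rho\}\Subset G .
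\]
Put $m=\Hn|_F$.

{\it Step 1: A Lipschitz domain.}
Let $h_0$ be $p$-harmonic in $Z\cap\{y_n>A(y')\}$ with the boundary values $y_n-A(y')$, and let $h_0=0$ in the rest of $Z$. At $m$-almost every $x$ we have $\Theta(\mu_{h_0},x)<\infty$, and then $h_0(y)=O(|y-x|)$ by Lemma \ref{growth}. Also, $m$ has positive density almost everywhere. So there is a compact $F_1\subset F$ with $m(F_1)>0$ such that, with $\delta_1=d(\cdot,F_1)$,
\begin{equation}\label{F1}
h_0\le C\delta_1\ \text{ in }Z,\qquad m(B^n(x,r))\ge cr^{n-1}\ \text{ for }x\in F_1,\ 0<r<r_0 .
\end{equation}
Let $F_1'$ be the projection of $F_1$ to $\R^{n-1}$, and put
\[
A_1(y')=A(y')+L\,d(y',F_1'),\qquad D=Z\cap\{y_n>A_1(y')\}.
\]
Then $D$ is a Lipschitz domain and $F_1\subset Z\cap\partial D$. Let $h$ be $p$-harmonic in $D$ with the boundary values $y_n-A_1(y')$, and let $h=0$ in $Z\setminus D$. In $D$ we have $0<h\le h_0\le C\delta_1$. By the theorem of Lewis and Nystr\"om and \eqref{C1a}, $\limsup_{r\to0}M_h(x,r)/r>0$ almost everywhere on $F_1$. At these points $\Theta(\mu_h,x)>0$ by Lemma \ref{growth}, and hence $\mu_h(F_1)>0$.

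{\it Step 2: Adding the part of $E$ near $F_1$.}
For small $t>0$ put
\[
E_t=(Z\setminus D)\cup\{y\in E:\delta_1(y)\le t\},\qquad f_t=h\,\eta(\delta_1/t).
\]
Let $v_t\in f_t+W_0^{1,p}(Z\setminus E_t)$ be $p$-harmonic in $Z\setminus E_t$. Then $v_t$ is a potential of $(Z,E_t)$ and $v_t\le h$. Since $h\le C\delta_1$ and $F_1$ has Lebesgue measure zero, $f_t\to h$ in $W^{1,p}(Z)$ as $t\to0$. By Lemma \ref{conv}(2), also $v_t\to h$. We claim that
\begin{equation}\label{holes}
\mu_{v_t}(D)\to0\quad\text{as }t\to0 .
\end{equation}

In $D$ the measure $\mu_{v_t}$ is carried by $E\cap\{\delta_1\le t\}$. Let $y\in D$ and $\delta_1(y)\le t$. Choose $z\in F_1$ with $|y'-z'|=d(y',F_1')$, and put $s=y_n-z_n$. Then $s\le(1+2L_0)t$ and $s>(L-L_0)|y'-z'|$, that is, $|y-(z+se)|<\varepsilon s/4$. Consider the pairs $(x,r)$ with
\[
x\in F\cap B^n(z,\varepsilon s/4),\qquad s<r<(1+\varepsilon/4)s .
\]
They satisfy $y\in B^n(x+re,\varepsilon r)$ and $\delta_1(x)\le r\le Ct$. By \eqref{F1}, their measure with respect to $r^{-n}\,dr\,dm(x)$ is at least $c$.

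Whenever $\delta_1(x)\le r\le Ct$, we have $v_t\le h\le Cr$ in $B^n(x+re,2\varepsilon r)$. Therefore Fubini's theorem and \eqref{massCap} give
\begin{align*}
\mu_{v_t}(D)&\le C\iint_{\{\delta_1(x)\le r\le Ct\}}\frac{\mu_{v_t}(E\cap B^n(x+re,\varepsilon r))}{r^{n-1}}\,\frac{dr}{r}\,dm(x)\\
&\le C\int_F\int_0^{Ct}\capa_p(x+re,E,\varepsilon r)\,\frac{dr}{r}\,dm(x),
\end{align*}
and \eqref{holes} follows by dominated convergence.

{\it Step 3: Comparison with $u$.}
By \eqref{holes} and Lemma \ref{approx}, $\mu_{v_t}(F_1)>0$ for some small $t$. In the open set $\{\delta_1<t\}$ the set $E$ is contained in $E_t$. Lemma \ref{carleman}, applied in this open set, gives $\mu_u(F_1)>0$.
\end{proof}

\section{Proof of Theorems \ref{thmCone} and \ref{thmConf}}

It remains to combine the results of the preceding sections.

\begin{nonsec}{\bf Proof of Theorem \ref{thmCone}.}
By Lemmas \ref{linear} and \ref{capUpper}, $\Hn(\Reg(u)\setminus C_p(E))=0$. The measure $\mu_u$ vanishes on every subset of $T=C_p(E)\cap\{\Theta=0\}$ of finite $\Hn$-measure, and so $\Hn(T)=0$ by Proposition \ref{lower}. The set $\{\Theta=\infty\}$ is $\Hn$-null as well. Hence $\Hn(C_p(E)\setminus\Reg(u))=0$. The remaining claims are contained in Lemma \ref{linear}.
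\hfill$\square$
\end{nonsec}

\begin{nonsec}{\bf Proof of Theorem \ref{thmConf}.}
Let $\mu_s$ be the restriction of $\mu_u$ to $\{\Theta=\infty\}$. By Theorems \ref{thmRect} and \ref{thmCone}, we only have to show that $\mu_u(\{\Theta=0\})=0$. Suppose that this is false. Since $u=0$ holds $\mu_u$-almost everywhere, Lemma \ref{growth} and Egorov's theorem yield a compact set $F$ with $\mu_u(F)>0$ on which $M_u(x,r)/r\to0$ uniformly.

After passing to a subset and applying a similarity, we have $F\subset B_1$, $\overline{B}_3\subset G$, and $u\le\delta\,\omega_0(\delta)$ in $B_3$. Here $\delta=d(\cdot,F)$, and $\omega_0$ is a bounded function with $\omega_0(0+)=0$. Let $\omega_1$ be a smooth concave function on $[0,\infty)$ with $\omega_1(0)=0$ and $\omega_1=1$ on $[1,\infty)$. Choose numbers $1\ge t_1>t_2>\dots\to0$ such that $\omega_0\le2^{-j}$ on $(0,t_j]$, and put
\[
\omega(t)=\sum_{j=1}^\infty2^{-j}\omega_1(t/t_j).
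\]
This function is admissible in \ref{setup}, and it satisfies $\omega(0+)=0$ and $\omega_0\le C\omega$. Thus $u\le C\psi(\delta)$ in $B_3$, and Proposition \ref{flatNull} gives $\mu_u(F)=0$, a contradiction.
\hfill$\square$
\end{nonsec}

\section{Cone points and uniform perfectness}

Finally, we show that a lower bound for the capacity density turns \eqref{wiener} into a purely geometric condition. Recall that a compact set $E$ with at least two points is \emph{uniformly perfect} if, for some $c\in(0,1)$, it meets the annulus $cr<|y-x|<r$ whenever $x\in E$ and $0<r<\operatorname{diam}(E)/2$. For such a set, $\capa_n(x,E,r)$ has a positive lower bound for all $x\in E$ and all small $r$ \cite[Thm 4.1]{JV}, \cite[Thm 1.2]{RSV}.

\begin{lemma}\label{fat}
Suppose that $\capa_p(y,E,r)\ge c$ for all $y\in E$ and $0<r<r_1$ with $\Bbn(y,r)\subset G$. Then $x\in E$ is a $p$-cone point if and only if it is the vertex of an open truncated cone in $G\setminus E$.
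\end{lemma}

\begin{proof}
If there is such a cone, the integrand in \eqref{wiener} vanishes for suitable $e$, $\varepsilon$, and $r_0$. Conversely, assume \eqref{wiener}. Suppose that $t$ is small and $y\in E\cap B^n(x+te,\varepsilon t/4)$. Then $\Bbn(y,\varepsilon t/2)\subset\Bbn(x+re,\varepsilon r)$ for $t<r<(1+\varepsilon/4)t$. By \eqref{capMono}, this interval contributes at least a fixed positive amount to \eqref{wiener}, which cannot happen for arbitrarily small $t$. So the balls $B^n(x+te,\varepsilon t/4)$ miss $E$ for all small $t$, and their union contains a truncated cone with vertex $x$.
\end{proof}

\begin{nonsec}{\bf Proof of Corollary \ref{corUP}.}
Let $1-u$ be the extremal function of the condenser for $p=n$. Since $G$ is bounded, $u$ is not identically zero. As $G\setminus E$ is connected, $u$ is a positive potential by Harnack's inequality. The claim follows from Theorem \ref{thmConf} and Lemma \ref{fat}.
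\hfill$\square$
\end{nonsec}

\begin{remark}
For $p>n$ the hypothesis of Lemma \ref{fat} holds for every $E$, because points have positive capacity. For $p\le n$ it cannot be omitted. Choose a sequence in the upper half-space which accumulates only on the hyperplane $\{y_n=0\}$ and at infinity, and which meets every truncated cone in that half-space with vertex on the hyperplane. Let $E$ be the union of $\{y_n\le0\}$ and of small closed balls around these points. If the radii decrease fast enough, the subadditivity of the capacity shows that every point of the hyperplane is a $p$-cone point. By Theorem \ref{thmCone} the hyperplane carries an absolutely continuous part of the measure, although it contains no ordinary cone points.
\end{remark}

\end{document}
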